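\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The singing arc and its return map:\\ from Poincar\'e to Loewner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e's lectures of 1908 on the singing arc, brought back to light by Ginoux, identify sustained oscillations with closed trajectories and attach to them an integral inequality which has been read as a stability criterion. This inequality holds on every closed trajectory, stable or not. It therefore leaves open the question of which oscillatory behaviours the equation allows.

We answer this question for an oscillatory equilibrium. Consider the law which gives each extremum of the capacitor's charge in terms of the preceding one. We prove that \emph{every} smooth or analytic decreasing diffeomorphism fixing the equilibrium is this law for \emph{exactly one} characteristic of the arc, of the same regularity, and that the characteristic is recovered by a linear minimum problem. The result is global and involves no small parameter. It rests on the fact that, in potential coordinates, Li\'enard's equation is Loewner's equation and its half-return map is a conformal welding.

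The results are stated in Section 1 and compared with earlier work in Section 2. Existence is proved in Section 3, uniqueness and the reconstruction formula in Section 4. In Section 5 we deduce that the positions and multipliers of the cycles can be prescribed, and that the return times determine a nonlinear restoring force as well. The last section discusses what becomes of Poincar\'e's condition.
\end{abstract}

\maketitle

\section{Poincar\'e's problem of the singing arc}

\subsection{The equation and the possibility condition}

In 1908, in a course on wireless telegraphy, Poincar\'e \cite{Poincare} described the charge $q$ of a capacitor fed by a singing arc by
\begin{equation}\label{arc}
Lq''+\rho q'+\theta(q')+Hq=0 .
\end{equation}
Here $L,\rho,H>0$, and $\theta$ is the electromotive force of the arc, a function which he did not know. Ginoux \cite{Ginoux} showed that these lectures link sustained oscillations to limit cycles twenty years before Andronov. He also presents the inequality
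\begin{equation}\label{ineq}
\int\theta(q')\,q'\,dt<0,
\end{equation}
taken over one period, as necessary and sufficient for stability.

This last reading has to be corrected. On any nonconstant periodic solution, multiplying \eqref{arc} by $q'$ shows that the integral equals $-\rho\int q'^2dt$. So \eqref{ineq} holds on unstable cycles too, for instance on that of the time-reversed Rayleigh equation. To learn what \eqref{arc} really imposes on the stability of its oscillations, one has to know which return maps it can produce.

\subsection{The half-return map}

After a change of time unit and a translation of $q$, the variables $x=\dot q$ and $y=-q$ turn \eqref{arc} into Li\'enard's system
\begin{equation}\label{lienard}
\dot x=y-F(x),\qquad \dot y=-x,\qquad F(0)=0 .
\end{equation}
For fixed $L,\rho,H$, every $F$ arises from some $\theta$. The extrema of the charge occur on the axis $x=0$.

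Fix $r\in\{\infty,\omega\}$, where $C^\omega$ means real analytic. Below, $I$ and $J$ are open intervals containing $0$, bounded or not. Functions with different domains count as different.
\begin{itemize}
\item A \emph{characteristic} is a function $F\in C^r(I)$ with $F(0)=0$ and $|F'(0)|<2$. The last condition says that the eigenvalues at the origin are not real.
\item A \emph{law} is a function $\sigma\in C^r(J)$ with $\sigma(0)=0$ and $\sigma'<0$.
\end{itemize}

\begin{lemma}\label{direct}
Let $F$ be a characteristic and $a\in I\setminus\{0\}$. The orbit through $(a,F(a))$ meets the $y$-axis in the past and in the future. Let $\alpha(a)$ and $\beta(a)$ be the ordinates of the first such meetings, and put $\alpha(0)=\beta(0)=0$. Then $\alpha,\beta\in C^r(I)$ and $\alpha'>0>\beta'$.
\end{lemma}

\begin{proof}
Take $a>0$; the other case is symmetric. In $x>0$ the curve $y=F(x)$ is crossed only downwards. So $x$ and $y$ both decrease along the forward orbit as long as $x>0$. If $y$ becomes very negative, then $\dot x\le-1$ and the axis is reached. If $y$ stayed bounded and the axis were never reached, the orbit would tend to the origin without turning around it, which non-real eigenvalues forbid. The backward orbit is treated in the same way.

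For $a\ne0$, the maps $\alpha$ and $\beta$ are transitions between transversals, hence local $C^r$ diffeomorphisms. Near $a=0$ put $(x,y)=a(\xi,\eta)$. The system
\begin{equation}\label{scaled}
\dot\xi=\eta-F(a\xi)/a,\qquad \dot\eta=-\xi,\qquad (\xi,\eta)(0)=(1,F(a)/a),
\end{equation}
is $C^r$ in $a$. At $a=0$ it is linear, and its orbit crosses $\xi=0$ transversally in both time directions. So $\alpha(a)/a$ and $\beta(a)/a$ are $C^r$ near $0$, the first positive and the second negative.
\end{proof}

Thus $\sigma_F=\beta\circ\alpha^{-1}$ is a law on $J=\alpha(I)$, the \emph{half-return map}. Poincar\'e's return map is $\sigma_F\circ\sigma_F$. The number $a=\alpha^{-1}(p)$ is the extremal current during the swing from $p$ to $\sigma_F(p)$. The symmetry $(x,y)\mapsto(-x,-y)$ replaces $F$ by $-F(-\,\cdot)$ and $\sigma_F$ by $-\sigma_F(-\,\cdot)$.

\subsection{Solution of the inverse problem}

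\begin{theorem}\label{main}
The correspondence $F\mapsto\sigma_F$ is a bijection from the set of $C^r$ characteristics onto the set of $C^r$ laws. Moreover:
\begin{enumerate}
\item[(i)] $F$ is odd if and only if $\sigma=\sigma_F$ is odd.
\item[(ii)] If a family of laws $\sigma_\lambda(p)$ is $C^r$ in $(p,\lambda)\in J\times\Lambda$, with $\Lambda\subset\R^n$ open, then $F_\lambda(x)$ is defined on an open set of pairs $(x,\lambda)$ and is $C^r$ there.
\item[(iii)] For $p\in J$ and $a=\alpha^{-1}(p)$,
\begin{equation}\label{bounds}
\int_0^p\sqrt{|\sigma'(s)|}\,\bigl(s-\sigma(s)\bigr)\,ds\;\le\; a^2\;\le\;\tfrac14\bigl(p-\sigma(p)\bigr)^2 .
\end{equation}
In particular, $I=\R$ if $J=\R$ and $\sigma'$ is bounded away from $0$.
\end{enumerate}
\end{theorem}

Both bounds in \eqref{bounds} are equalities for $F=0$. Some hypothesis is needed to get $I=\R$: for $F=\tan x$ on $(-\pi/2,\pi/2)$ one has $|\alpha(a)|\ge|F(a)|$, so $J=\R$.

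Although $F\mapsto\sigma_F$ is nonlinear, its inverse is computed by a linear problem. Let $\HH$ be the upper half-plane.

\begin{theorem}\label{dirichlet}
Let $\sigma=\sigma_F$, let $p\in J$ be positive, and let $a=\alpha^{-1}(p)$. Consider the real functions $w\in C(\overline\HH)\cap C^1(\HH)$ which tend to $0$ at infinity and satisfy
\[
w(\sigma(s))-w(s)=s-\sigma(s)\qquad(0\le s\le p).
\]
Exactly one of them, $w_p$, minimizes $\iint_\HH|\nabla w|^2$, and
\[
a^2=\frac2\pi\iint_\HH|\nabla w_p|^2,\qquad F(a)=p+w_p(p).
\]
\end{theorem}

The values of $F$ for $a<0$ follow by symmetry.

\section{The direct and inverse problems after Poincar\'e}

\subsection{Counting and prescribing the cycles (1925--2026)}

Most of the theory goes from $F$ to the cycles. \'Elie and Henri Cartan \cite{Cartan} proved existence by means of a return diagram, and Li\'enard \cite{Lienard} gave conditions for uniqueness and stability. Recent steps on this line are the bound of two cycles for quintic $F$ in the preprint \cite{quintic} and the criteria of Cao, Chen and Tang \cite{CCT}.

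In the other direction, Lins, de Melo and Pugh \cite{LMP} produced any finite number of cycles by perturbing a centre. Coll, Dumortier and Prohens \cite{CDP} realized all finite configurations of cycles by Li\'enard equations with a nonlinear restoring force. Margalef-Bentabol and Peralta-Salas \cite{MP} prescribed periods, multiplicities and stabilities with general polynomial vector fields. These results prescribe finitely many data. Theorem \ref{main} prescribes the whole return map, within the class \eqref{lienard}.

\subsection{Urabe, Loray and the reconstruction of an equation (1962--2012)}

For undamped oscillators, Urabe \cite{Urabe} and later Kamimura and Kaneya \cite{KK} reconstructed the restoring force from periods and amplitudes. Loray \cite{Loray}, improving results of Str\'o\.zyna and \.Zo\l\k{a}dek, obtained normal forms of Li\'enard type for germs of analytic vector fields by gluing and uniformization. His theorem is the closest precedent we know for the existence part of Theorem \ref{main}. It is local and analytic, and it allows a change of coordinates, so that it does not prescribe the return map in the given coordinate on the axis.

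\subsection{Loewner's equation and conformal welding (1923--2022)}

In $x>0$, use the classical potential coordinate $u=x^2/2$ and put $\phi(u)=F(\sqrt{2u})$. The orbits of \eqref{lienard} satisfy
\begin{equation}\label{loewner}
\frac{dy}{du}=\frac1{\phi(u)-y}.
\end{equation}
Up to a factor $2$ in the time, this is the backward half-plane form of Loewner's equation \cite{Loewner}, with driving function $\phi$. In that theory, two real points which reach $\phi$ at the same time are said to be \emph{welded}; see Marshall and Rohde \cite{MR}, Lind \cite{Lind}, and Margarint and Mesikepp \cite{MM}. Here the welded points are $p$ and $\sigma_F(p)$. We know of no published use of this coincidence in the study of Li\'enard systems.

Several tools below are borrowed. The quasiconformal construction of a slit from its welding is standard (see \cite{MR}), and so is the derivation of Loewner's equation from Schwarz's formula. Earle and Epstein \cite{EE} used quasiconformal variations to prove the regularity of driving functions. Minimum principles for slit maps go back to Hilbert and Courant \cite{Courant}.

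Two further points have to be settled here. First, $\phi$ generally has a square-root singularity at $u=0$, and the half-planes $x>0$ and $x<0$ are welded separately; yet the two halves of $F$ must join in a $C^r$ way. Second, the amplitude must be shown to be a regular parameter. They are treated in Sections \ref{sec:weld} and \ref{sec:amp}.

\section{From the return map to the characteristic}

Throughout this section $\sigma\in C^r(J)$ is a law. We use the following classical facts \cite{AB}, \cite[Chapters 3 and 5]{AIM}.

\begin{itemize}
\item[(Q1)] Let $\mu$ range over the open unit ball of $L^\infty$ of a fixed disc, and extend it by zero. There is a unique quasiconformal homeomorphism $\Phi$ of $\C$ with $\bar\partial\Phi=\mu\,\partial\Phi$ and $\Phi(z)=z+e/z+O(z^{-2})$. The value $\Phi(z)$ is continuous in $(\mu,z)$. The numbers $e$ and $\Phi(z)$ are holomorphic in $\mu$.
\item[(Q2)] Quasiconformal maps preserve sets of zero area. Composition with them preserves $W^{1,2}_{\rm loc}$ and changes Dirichlet integrals by a bounded factor. Two of them with the same Beltrami coefficient differ by a conformal map.
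\end{itemize}

\subsection{Welding at all scales}\label{sec:weld}

For $p\in J$ and $0\le s\le1$, put
\[
\sigma_p(s)=\sigma(ps)/p\quad(p\neq0),\qquad \sigma_0(s)=\sigma'(0)s .
\]
Negative $p$ is allowed, and this is what will join the two halves of $F$. The map $p\mapsto\sigma_p'=\sigma'(p\,\cdot)$ is $C^r$ from $J$ to $C[0,1]$. In the analytic case this follows by extending $\sigma$ holomorphically near a compact segment.

Choose $R>\max(1,-\sigma_p(1))$; one $R$ serves for all nearby $p$. Let $\ell_p$ be the increasing homeomorphism of $\R$ which is the identity outside $(-R,0)$, is affine on $[-R,-1]$, and satisfies $\ell_p(-s)=\sigma_p(s)$ for $0\le s\le1$. With $\chi(\eta)=\max(0,1-|\eta|)$, set
\[
A_p(\xi+i\eta)=\xi+\chi(\eta)\bigl(\ell_p(\xi)-\xi\bigr)+i\eta .
\]
Its $\xi$-derivative is a convex combination of $1$ and $\ell_p'$. So $A_p$ is a bi-Lipschitz, orientation-preserving homeomorphism of $\C$. It commutes with conjugation and is the identity outside a fixed rectangle.

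The map $Q(z)=\sqrt{z^2-1}\sim z$ sends $\C\setminus[-1,1]$ conformally onto $\C\setminus[-i,i]$. On $\overline\HH$ it identifies $s$ with $-s$ for $0\le s\le 1$. Let $\mu_p$ be the Beltrami coefficient of $A_p\circ Q^{-1}$:
\[
\mu_p\circ Q=\frac{\bar\partial A_p}{\partial A_p}\cdot\frac{Q'}{\overline{Q'}} .
\]
The first derivatives of $A_p$ are affine functions of $\sigma_p'$, and $\re\partial A_p\ge\frac12$. Hence $p\mapsto\mu_p$ is $C^r$ with values in the open unit ball of $L^\infty$ of a fixed disc.

Let $\Phi_p$ and $e(p)$ be given by (Q1). By uniqueness $\Phi_p$ commutes with conjugation, and so it preserves $\R$ and $\HH$. By (Q2), the map $\hat f_p=\Phi_p\circ Q\circ A_p^{-1}$ is conformal off $[\sigma_p(1),1]$. Its expansion is $\hat f_p(z)=z-c(p)/z+O(z^{-2})$. The real numbers
\[
c(p)=\tfrac12-e(p),\qquad b(p)=\hat f_p(1)=\Phi_p(0)
\]
are $C^r$ functions of $p$, by (Q1). Put
\[
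U(p)=p^2c(p),\qquad B(p)=p\,b(p),\qquad f_p(z)=p\hat f_p(z/p)\quad(p>0),\qquad f_0=\mathrm{id}.
\]
For $p>0$, the construction gives the following properties.
\begin{itemize}
\item $f_p(z)$ is continuous in $(p,z)$ for $z\in\overline\HH$. It maps $\HH$ conformally onto $\HH$ minus an arc of zero area, with tip $f_p(0)$ and base $B(p)$.
\item $f_p(s)=f_p(\sigma(s))$ for $0\le s\le p$, no other points are identified, and $f_p(p)=B(p)$.
\item $\im f_p>0$ on $(\sigma(p),p)$, while $f_p$ is real and increasing on the rest of $\R$.
\item $f_p(z)=z-U(p)/z+O(z^{-2})$ at infinity.
\end{itemize}

\begin{lemma}\label{remove}
Let $p>0$. Let $v$ be continuous on $\overline\HH\setminus\{0\}$ and $C^1$ in $\HH$, with finite Dirichlet integral on bounded sets. Suppose that $v(s)=v(\sigma(s))$ for $0<s\le p$.
\begin{enumerate}
\item[(a)] The function $v\circ f_p^{-1}$ extends continuously to $\overline\HH\setminus\{f_p(0)\}$ and belongs to $W^{1,2}_{\rm loc}(\HH\setminus\{f_p(0)\})$.
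\item[(b)] If $v$ is holomorphic and bounded on bounded sets, then $v=k\circ f_p$ with $k$ holomorphic in $\HH$ and continuous on $\overline\HH$. If, in addition, $v$ is real on $\R\setminus(\sigma(p),p)$ and $v(z)-z\to0$ at infinity, then $v=f_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $V=v(p\,A_p\circ Q^{-1})$ takes the same values on the two sides of the segment $[0,i)$. So it is continuous on $\overline\HH\setminus\{i\}$. By (Q2) its gradient is square integrable on each side of the segment. A continuous function with this property is $W^{1,2}$ across a straight segment. Composing with $\Phi_p^{-1}$ gives (a).

In (b), the function $k=v\circ f_p^{-1}$ satisfies $\bar\partial k=0$ almost everywhere. By (a) and Weyl's lemma it is holomorphic except possibly at the tip, where it is bounded, so that the singularity is removable. Under the last hypotheses $k$ is real on $\R$. It reflects to an entire function with $k(z)-z\to0$, so $k$ is the identity.
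\end{proof}

The Dirichlet condition is automatic when $v$ is holomorphic, injective and bounded on bounded sets. Part (b) therefore shows that $b(p)$ and $c(p)$ depend only on the function $\sigma_p$, and not on $R$. This is also true for $p\le0$, because of two remarks.
\begin{itemize}
\item[(S1)] For $p<0$, the function $\sigma_p$ is the one attached at $-p$ to the law $-\sigma(-\,\cdot)$.
\item[(S2)] The function $\sigma_0$ is the one attached at every $p$ to the linear law $s\mapsto\sigma'(0)s$.
\end{itemize}
Thus $b,c,B,U$ are well-defined $C^r$ functions on all of $J$.

\subsection{The differential equation of the welded maps}

\begin{lemma}\label{flow}
One has $c>0$ on $J$, and $U'(s)\ge0$ for $s\ge0$. Let $p>0$, and let $z$ be real with $z\ge p$ or $z\le\sigma(p)$. Then $y(s)=f_s(z)$ is continuous on $[0,p]$ and solves
\begin{equation}\label{ode}
y'=\frac{U'(s)}{B(s)-y}\quad(0\le s<p),\qquad y(0)=z .
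\end{equation}
\end{lemma}

\begin{proof}
Let $0\le s<s_1$ belong to $J$. By Lemma \ref{remove}(b), or trivially if $s=0$, we have $f_{s_1}=k\circ f_s$. The function $k$ has nonnegative imaginary part. It is real on $\R$ outside the interval $E=[f_s(\sigma(s_1)),f_s(s_1)]$, and $k(z)=z-(U(s_1)-U(s))/z+O(z^{-2})$. Schwarz's formula gives, for real $z\notin[\sigma(s_1),s_1]$,
\[
f_{s_1}(z)-f_s(z)=\int_E\frac{d\nu(\xi)}{\xi-f_s(z)},\qquad d\nu=\frac1\pi\im k\,d\xi,\qquad \nu(E)=U(s_1)-U(s).
\]
So $U$ is nondecreasing for $s\ge0$. The case $s=0$ shows that $U(s_1)>0$, and that $f_{s_1}(z)\to z$ as $s_1\to0$. By (S1) and (S2), $c>0$ everywhere.

As $s_1\downarrow s$, the interval $E$ shrinks to the point $B(s)$. Dividing by $s_1-s$ gives \eqref{ode} for the right derivative. A continuous function with a continuous right derivative is $C^1$.
\end{proof}

\subsection{The amplitude is a regular parameter}\label{sec:amp}

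For $0\le s\le p$, put
\[
y_+(s)=f_s(p),\qquad y_-(s)=f_s(\sigma(p)),\qquad Z_\pm=y_\pm-B,\qquad D(s,p)=y_+(s)-y_-(s).
\]
Then $Z_+>0>Z_-$ for $s<p$, and both vanish at $s=p$.

\begin{lemma}\label{amplitude}
For positive $s,p\in J$,
\[
U'(s)\ge\tfrac12\sqrt{|\sigma'(s)|}\,\bigl(s-\sigma(s)\bigr)>0,\qquad 8U(p)\le\bigl(p-\sigma(p)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{ode}, $\partial_s\log D=-U'/(Z_+|Z_-|)$. Since $D^2\ge4Z_+|Z_-|$, we get $\partial_sD^2\le-8U'$. Integration over $[0,p]$ gives the second inequality.

For the first, we estimate $D$ from below and from above. Differentiating \eqref{ode} with respect to the initial value gives
\[
f_s'(p)=\exp\int_0^s\frac{U'}{Z_+^2},\qquad f_s'(\sigma(p))=\exp\int_0^s\frac{U'}{Z_-^2}.
\]
Two applications of the inequality of arithmetic and geometric means yield
\begin{align*}
\partial_pD&=f_s'(p)+|\sigma'(p)|\,f_s'(\sigma(p))\\
&\ge2\sqrt{|\sigma'(p)|}\,\exp\int_0^s\frac{U'}{Z_+|Z_-|}
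=2\sqrt{|\sigma'(p)|}\;\frac{p-\sigma(p)}{D}.
\end{align*}
As $D(s,s)=0$, it follows that
\begin{equation}\label{lower}
D(s,p)^2\ge4\int_s^p\sqrt{|\sigma'(\xi)|}\,\bigl(\xi-\sigma(\xi)\bigr)\,d\xi .
\end{equation}

Let $B^*$ and $B_*$ be the maximum and minimum of $B$ on $[s,p]$. At the points of this interval where $y_+>B^*$,
\[
\bigl((y_+-B^*)^2\bigr)'=-2U'\,\frac{y_+-B^*}{y_+-B}\ge-2U' .
\]
Since $y_+(p)\le B^*$, we obtain $y_+(s)\le B^*+\sqrt{2(U(p)-U(s))}$. In the same way $y_-(s)\ge B_*-\sqrt{2(U(p)-U(s))}$. Because $B$ and $U$ are $C^1$,
\[
D(s,p)^2\le8U'(s)(p-s)+o(p-s)\qquad(p\downarrow s).
\]
Comparison with \eqref{lower} proves the first inequality.
\end{proof}

\subsection{Existence of the characteristic}\label{sec:exist}

Define $a(p)=p\sqrt{2c(p)}$, a $C^r$ function on $J$ with $a'(0)>0$. For $p>0$ we have $aa'=U'>0$ by Lemma \ref{amplitude}, and (S1) gives $a'>0$ for $p<0$. Hence $a$ is a $C^r$ diffeomorphism of $J$ onto an open interval $I$. Put
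\begin{equation}\label{defF}
F=B\circ a^{-1}\in C^r(I).
\end{equation}

Fix $p>0$. By \eqref{ode}, the curves $s\mapsto(a(s),y_\pm(s))$ satisfy $dy/dx=x/(F(x)-y)$. They start at $(0,p)$ and $(0,\sigma(p))$, lie respectively above and below $y=F(x)$, and end at the regular point $(a(p),F(a(p)))$. Together they form an orbit of \eqref{lienard} going from $(0,p)$ to $(0,\sigma(p))$ in $x>0$. By (S1), the same holds for $p<0$ in $x<0$.

It remains to check the eigenvalues. We have $F'(0)=\kappa$, where $\kappa=b(0)/\sqrt{2c(0)}$. By (S2), the construction applied to the linear law produces the function $\kappa x$. So the linear system has an orbit crossing the half-plane $x>0$ from the positive to the negative $y$-axis. If $|\kappa|\ge2$, an invariant half-line would prevent this. Thus $F$ is a characteristic, $\alpha=a^{-1}$, and $\sigma_F=\sigma$.

\section{From the characteristic back to the welding}

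\subsection{Uniqueness}

Now let $F$ be any characteristic, and let $f_p,U,B$ be constructed from $\sigma=\sigma_F$. Fix a positive $a\in I$, and put $p=\alpha(a)$ and $u_1=a^2/2$. For $z\in\HH$, let $h_u(z)$ be the solution of \eqref{loewner} with $h_0(z)=z$. We shall prove that $h_{u_1}=f_p$.

The equation implies two estimates:
\begin{itemize}
\item[(E1)] $\im h_u$ increases, and $\partial_u(\im h_u)^2\le2$.
\item[(E2)] $\re h_u$ always moves towards $\phi(u)$. On any interval it therefore stays in the convex hull of its initial value and of the values of $\phi$.
\end{itemize}
So $h_{u_1}$ is defined on $\HH$ and is bounded on bounded sets. It is holomorphic and injective, and $h_{u_1}(z)=z-u_1/z+O(z^{-2})$.

The distance between two real solutions lying on the same side of $\phi$ increases with $u$. Hence a real solution starting outside $[\sigma(p),p]$ does not meet $\phi$ on $[0,u_1]$. So $h_{u_1}$ extends continuously to these points, with real values.

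Next let $0<s\le p$, and put $u_0=\alpha^{-1}(s)^2/2$. The real solutions starting at $s$ and at $\sigma(s)$ exist on $[0,u_0)$ and tend to $\phi(u_0)$. Use continuous dependence up to a time $u<u_0$, then (E1) and (E2) on $[u,u_0]$, and let $u\uparrow u_0$. This gives
\begin{equation}\label{hit}
h_{u_0}(z)\to\phi(u_0)\qquad\text{as $z\to s$ or $z\to\sigma(s)$ in $\HH$}.
\end{equation}
In particular, $h_{u_1}$ has the limit $F(a)$ at $p$ and at $\sigma(p)$.

Suppose $s<p$. On $[u_0,u_1]$ the derivative $\phi'$ is bounded. The function $Z=h_u-\phi(u)$ takes values in $\HH$ and satisfies
\[
(Z^2)'=-2-2\phi'Z .
\]
Consider solutions with $|Z(u_0)|\le\varepsilon$. Below, $C$ and $\delta$ denote positive constants independent of the small number $\varepsilon$.

By (E1) and (E2) these solutions are uniformly bounded, so $|Z|^2\le\varepsilon^2+C(u-u_0)$. Choose $\delta$ so that $|2\phi'Z|\le\frac12$ on $[u_0,u_0+\delta]$ whenever $\varepsilon^2\le\delta$. Then $\re Z^2\le-\frac12(u-u_0)$ for $\varepsilon^2\le u-u_0\le\delta$. Since $(\im Z)^2\ge-\re Z^2$ and $\im Z$ increases,
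\[
\im Z\ge C^{-1}\sqrt{u-u_0}\qquad\text{on }[u_0+\varepsilon^2,u_1].
\]
On this interval, two such solutions satisfy
\[
\bigl|(Z_1^2-Z_2^2)'\bigr|=2|\phi'|\,\frac{|Z_1^2-Z_2^2|}{|Z_1+Z_2|}\le\frac{C}{\sqrt{u-u_0}}\,|Z_1^2-Z_2^2| ,
\]
and $|Z_1^2-Z_2^2|=O(\varepsilon^2)$ at its left end. The coefficient is integrable, so Gronwall's inequality gives $Z_1(u_1)-Z_2(u_1)=O(\varepsilon^2)$. By \eqref{hit} and Cauchy's criterion, $h_{u_1}$ has limits at $s$ and at $\sigma(s)$, and they are equal.

Thus $h_{u_1}$ extends continuously to $\overline\HH\setminus\{0\}$ and satisfies all the hypotheses of Lemma \ref{remove}(b). Hence $h_{u_1}=f_p$. Comparing the expansions at infinity and the values at $p$, we find
\begin{equation}\label{recover}
a^2=2U(p),\qquad F(a)=B(p).
\end{equation}
The same holds for $a<0$ by symmetry. So $F$ and its domain are those of \eqref{defF}, and $F\mapsto\sigma_F$ is a bijection.

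Assertion (i) of Theorem \ref{main} follows from uniqueness and the symmetry $(x,y)\mapsto(-x,-y)$. For (ii), the coefficient $\mu$ is $C^r$ in $(p,\lambda)$, hence so are $b$ and $c$. One then applies the inverse function theorem to $(p,\lambda)\mapsto(a(p,\lambda),\lambda)$. Assertion (iii) follows from Lemma \ref{amplitude}, \eqref{recover} and symmetry. Theorem \ref{main} is proved.\qed

\subsection{The reconstruction formula}

We now prove Theorem \ref{dirichlet}. Write $z=\xi+i\eta$ and put $w_p=\re(f_p(z)-z)$. This function is admissible, and $p+w_p(p)=B(p)=F(a)$.

To compute its Dirichlet integral, let $\Delta$ be the upper half-disc of large radius $R$. The area formula, and integration along horizontal lines, give respectively
\[
\iint_\Delta|f_p'|^2=\frac{\pi R^2}2+O(R^{-2}),\qquad
\iint_\Delta\re f_p'=\frac\pi2\bigl(R^2-U(p)\bigr)+O(R^{-1}).
\]
Therefore $\iint_\HH|\nabla w_p|^2=\iint_\HH|f_p'-1|^2=\pi U(p)=\pi a^2/2$.

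Let $w$ be admissible with finite Dirichlet integral, and put $v=w-w_p$. Then $v(s)=v(\sigma(s))$ for $0\le s\le p$. Suppose first that $v$ has bounded support. By conformal invariance,
\[
\iint_\HH\nabla w_p\cdot\nabla v=\iint_\HH\partial_\xi(v\circ f_p^{-1})-\iint_\HH\partial_\xi v=0 .
\]
Indeed, by Lemma \ref{remove}(a), both integrands have integral zero on almost every horizontal line.

In general, multiply $v$ by a cutoff equal to $1$ on $|z|\le R$, with gradient $O(1/R)$ and support in $|z|\le2R$. Since $v$ is bounded and $\nabla w_p=O(|z|^{-2})$, the error tends to $0$ as $R\to\infty$. Hence
\[
\iint_\HH|\nabla w|^2=\iint_\HH|\nabla w_p|^2+\iint_\HH|\nabla v|^2 .
\]
As $v$ vanishes at infinity, $w_p$ is the unique minimizer.\qed

\section{Consequences for sustained oscillations}

\subsection{Positions and multipliers of the cycles}

\begin{corollary}\label{cycles}
\leavevmode
\begin{enumerate}
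\item[(a)] Let $E$ be a relatively closed subset of $(0,\infty)$, and mark each complementary interval ``outward'' or ``inward''. There is an odd $F\in C^\infty(\R)$ whose periodic orbits are exactly those through $(0,p)$, $p\in E$, and whose orbits spiral in each gap as marked.
\item[(b)] Let $0<p_1<\dots<p_n$ and $m_1,\dots,m_n>0$. There is an odd polynomial $F$ which has, for each $j$, a periodic orbit through $(0,p_j)$ with Floquet multiplier $m_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\sigma=-\psi$ with $\psi$ odd and increasing, the return map is $\psi\circ\psi$. The periodic orbits then correspond to the positive fixed points $p$ of $\psi$, and their multipliers are $\psi'(p)^2$.

For (a), a sum of small bump functions gives an odd smooth $\psi$ with $|\psi'-1|\le\frac12$ such that $\psi(p)-p$ vanishes on $E$ and has the required strict sign in each gap. Apply Theorem \ref{main}.

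For (b), let $\lambda_0=(p_j,\sqrt{m_j})_j\in\R^{2n}$. For $\lambda$ near $\lambda_0$, choose a smooth family of odd functions $\psi_\lambda$ on $\R$, with derivatives bounded below by a positive constant, such that $(\psi_\lambda(p_j),\psi_\lambda'(p_j))_j=\lambda$. Theorem \ref{main} gives a smooth family of odd characteristics $F_\lambda$ on $\R$.

Approximate $F_\lambda(x)$ in $C^2$, on a large compact set, by a polynomial in $(x,\lambda)$ which is odd in $x$. The data $(-\sigma(p_j),-\sigma'(p_j))_j$ of the approximating system form a continuous function of $\lambda$. It is uniformly close to the identity on a fixed small ball around $\lambda_0$. By Brouwer's theorem it takes the value $\lambda_0$.
\end{proof}

Theorem \ref{main} also applies to systems which are not of Li\'enard type. Take any $C^r$ planar vector field having an equilibrium with non-real eigenvalues at the origin, and transverse to the $y$-axis elsewhere. Suppose that the orbits issued from an interval $J$ of the axis return to it on the opposite side of the origin. The rescaling used in Lemma \ref{direct} shows that its half-return map is a law. So exactly one system \eqref{lienard} has the same half-return map. By Theorem \ref{main}(ii), the same is true of families, and hence of the bifurcations of their nested cycles.

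\subsection{Return times and the restoring force}

Consider now
\begin{equation}\label{general}
\dot x=y-F(x),\qquad \dot y=-g(x),
\end{equation}
where $F,g\in C^\infty(I)$, $F(0)=g(0)=0$, $xg(x)>0$ for $x\ne0$, and $F'(0)^2<4g'(0)$. Let $\tau(p)$ be the duration of the swing from $p$ to $\sigma(p)$.

\begin{theorem}\label{times}
The pair $(\sigma,\tau)$ determines both $F$ and $g$.
\end{theorem}

\begin{proof}
The classical substitution $X=\operatorname{sgn}(x)\bigl(2\int_0^xg\bigr)^{1/2}$ is a smooth diffeomorphism; write $x=\Xi(X)$. In the time $t_0$ defined by $dt=\Xi'(X)\,dt_0$, system \eqref{general} becomes \eqref{lienard} with characteristic $F\circ\Xi$. By Theorem \ref{main}, this characteristic is determined by $\sigma$.

For two systems with the same pair $(\sigma,\tau)$, the function $m=\Xi_1'-\Xi_2'$ thus satisfies $\int m(X)\,dt_0=0$ along every swing. We show that $m=0$ for $X\ge0$; the other side is symmetric.

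Put $X=a\xi$ as in \eqref{scaled}. Along the swing, $\xi$ has a single critical point, a nondegenerate maximum equal to $1$. So $\zeta=\pm\sqrt{1-\xi}\in[-1,1]$ is a regular parameter, smoothly in $a\ge0$. The even part of $dt_0/d\zeta$ is a smooth function of $\zeta^2$ and $a$. Hence
\begin{equation}\label{abel}
\int_0^1m(a\xi)\,K(\xi,a)\,\frac{d\xi}{\sqrt{1-\xi}}=0,
\end{equation}
with $K$ smooth and positive for $0\le\xi\le1$ and $a\ge0$. A first nonzero Taylor coefficient of $m$ at $0$ would contradict \eqref{abel}. So $m$ is flat at $0$.

Following Abel, multiply \eqref{abel} by $\sqrt{a/(A-a)}$ and integrate over $0<a<A$. This gives $\int_0^Am(X)N(X,A)\,dX=0$, where
\[
N(X,A)=\int_0^1K(X/a,a)\,\frac{dv}{\sqrt{v(1-v)}},\qquad a=X+v(A-X).
\]
Here $N(A,A)=\pi K(1,A)>0$. Since $a\ge X$ and $a\ge vA$, we have $vX/a^2\le1/A$. So $|\partial_AN|\le C/A$ for $0<A\le A_0$, where $A_0$ is any fixed amplitude. Differentiation with respect to $A$ gives
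\[
|m(A)|\le\frac{C'}{A}\int_0^A|m| .
\]
The numbers $M_n=\sup_{0<A\le A_0}|m(A)|/A^n$ are finite by flatness, and they satisfy $M_n\le C'M_n/(n+1)$. Taking $n$ large gives $m=0$.

Thus $\Xi$ is determined. So are $F$ and $g$, since $F\circ\Xi$ is known and $g(\Xi(X))=X/\Xi'(X)$.
\end{proof}

\section{Discussion}

Poincar\'e called \eqref{ineq} a condition of possibility, and the name is exact: it says that the arc supplies the energy which the resistance dissipates. All the cycles of Corollary \ref{cycles} satisfy it, whatever their multipliers. More generally, Theorem \ref{main} shows that the form of the singing arc equation imposes nothing on the half-return map beyond regularity and monotonicity. A theorem of uniqueness or of stability therefore needs a hypothesis on the shape of $\theta$, as Li\'enard's does.

Conversely, the function which Poincar\'e had to leave unknown is determined by the successive extrema of the charge, and Theorem \ref{dirichlet} computes it. The choice of the charge matters. The diagram of the Cartans relates successive extrema of the current. For every even $F$ that map is $a\mapsto-a$, by reversibility, so in general it does not determine the characteristic.

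Three questions are left aside. We have not treated the case $|F'(0)|\ge2$, where the equilibrium is a node. We have not described which pairs $(\sigma,\tau)$ occur in Theorem \ref{times}. Finally, Corollary \ref{cycles} gives no bound on the degree of the polynomial, so it does not bear on the number of cycles possible in a given degree.

\end{document}
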